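\documentclass[leqno,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\N}{\mathbb{N}}\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\THH}{THH}\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\can}{can}
\newcommand{\triv}{\mathrm{triv}}

\begin{document}
\title[The $K$-Theoretic Novikov Conjecture]{Cyclic Homology and the $K$-Theoretic Novikov Conjecture for Residually Finite Groups}
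\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{assembly map, cyclic homology, cyclotomic trace}
\subjclass[2020]{19D55, 19D50, 20E26}

\begin{abstract}
We prove that the assembly map for the algebraic $K$-theory of the integral group ring is rationally injective for every residually finite group, and more generally for every group that is locally embeddable into finite groups. Nothing is assumed about the homology or the large-scale geometry of the group. The proof compares two estimates on the cyclic nerve, filtered by word length. The first says that a relation in $K$-theory yields congruences whose $p$-adic precision grows linearly with the length. The second says that, on loops of length $L$, a rational group cohomology class becomes integral after multiplication by a constant and by $m!$ times the $m$-th power of the periodicity class, where $m$ is an arbitrarily small fraction of $L$.
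\end{abstract}

\maketitle

\section*{Introduction}
Loday's assembly map relates the homology of a group $\Gamma$ to the algebraic $K$-theory of its group ring. Rationally it takes the form
\begin{equation}\label{eq:assembly}
\bigoplus_{s+t=n}H_s(\Gamma;\Q)\otimes K_t(\Z)\longrightarrow K_n(\Z\Gamma)\otimes\Q .
\end{equation}
The \emph{$K$-theoretic Novikov conjecture}, which grew out of Hsiang's address~\cite{Hs}, asserts that this map is injective for every group. It would follow from the Farrell--Jones conjecture (see the survey~\cite{RV}).

The known cases come from two methods. The first uses traces. B\"okstedt--Hsiang--Madsen~\cite{BHM} proved the conjecture when all the groups $H_s(\Gamma;\Z)$ are finitely generated. L\"uck--Reich--Rognes--Varisco~\cite{LRRV} extended this to the Farrell--Jones assembly map, again under finiteness hypotheses. Yu~\cite{Yu} treated all groups, but with the Schatten class operators in place of $\Z$. The second method is controlled topology. It underlies the proofs of the Farrell--Jones conjecture for particular classes of groups. It also gives injectivity for groups of finite asymptotic dimension or finite decomposition complexity that have suitably finite classifying spaces (see~\cite{Ba,CG,RTY,Ka}). A general residually finite group is out of reach of both methods: its homology need not be finitely generated, and its Cayley graph may contain expanders~\cite{Os}. To our knowledge the conjecture was open for this class.

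Recall that $\Gamma$ is \emph{locally embeddable into finite groups} (LEF) if every finite subset of $\Gamma$ has an injection into a finite group which respects the products that stay in the subset. Residually finite groups are LEF. We prove the following result.

\begin{mainthm}
If $\Gamma$ is an LEF group, in particular if $\Gamma$ is residually finite, then the map~\eqref{eq:assembly} is injective for all $n$.
\end{mainthm}

The obstacle to removing the finiteness hypothesis in~\cite{BHM} is that the cyclotomic trace detects $K_t(\Z)$ only after $p$-completion. Completion destroys the divisible classes in $H_s(\Gamma;\Z)$. Equivalently, a rational cohomology class of $\Gamma$ may have unbounded denominators. We get around this by working with chains, where word length is still visible.

We use a formula from Ponge's treatment of the cyclic homology of crossed products~\cite{Po}, which builds on Burghelea's computation for group rings~\cite{Bu}. There the cyclic module is split along conjugacy classes and each piece is described by explicit chain-level formulas. On the infinite order pieces the periodicity operator is then identified with an Euler class. We work with the \emph{homogeneous} component, the one indexed by the identity. The explicit formulas turn it into a space of step loops in $\Gamma$, filtered by length. A multiple of a power of the periodicity class $u$ is the Euler class of a vector bundle on this space, so it is supported near the zeros of any section. We construct a section, of a bundle of very small rank, which vanishes only at loops that stay on average within a fixed distance of some point. On such loops denominators are bounded. This gives the integrality result, Theorem~\ref{thm:integrality}.

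The other half of the proof is a quantitative form of the cyclotomic trace (Proposition~\ref{prop:growth}). It shows that a class in the kernel of~\eqref{eq:assembly} forces $p$-divisibility at a rate that is linear in the length. The two estimates are incompatible.

Several ideas are borrowed. The detection of $K_t(\Z)$ is that of~\cite{BHM}. Competitions with exponential random shifts come from Miller--Peng--Xu~\cite{MPX}, and Lemma~\ref{lem:sampling} is a form of Maurey's empirical method. Trading entropy for dimension, and the use of markers, are familiar from mean dimension theory~\cite{LW}. Section~\ref{sec:growth} is inspired by Monsky--Washnitzer overconvergence and by Efimov's work on localizing motives~\cite{Ef}. As we understand it, a comparison between degree and word length also drives the recent proof of the Bass conjecture~\cite{OA}. That work concerns the infinite order components and is not used here.

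We do not prove the conjecture for all groups. Finite quotients are needed in Proposition~\ref{prop:ties} and in the transfer that ends Section~\ref{sec:integrality} (see Remark~\ref{rmk:limit}).

The plan is as follows. Section~\ref{sec:background} collects the facts on cyclotomic spectra that we use. Section~\ref{sec:loops} describes the homogeneous component. Section~\ref{sec:ties} contains a probabilistic estimate, from which the integrality theorem is deduced in Section~\ref{sec:integrality}. Section~\ref{sec:growth} bounds the growth of the cyclotomic trace. The Main Theorem is proved in Section~\ref{sec:proof}.

\section{Background on Cyclotomic Spectra}\label{sec:background}
In this section we fix notation and state the results that we quote. Throughout the paper $p$ is an odd regular prime, for instance $p=3$. We write $\T$ for the circle group, $C_p$ for its subgroup of order $p$, $\bS$ for the sphere spectrum, and $K$ for nonconnective $K$-theory.

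\subsection{The cyclotomic trace}
We follow~\cite{NS} and keep only the prime $p$. A \emph{cyclotomic spectrum} is a spectrum $X$ with a $\T$-action and an equivariant map $\varphi:X\to X^{tC_p}$. Here the target carries the residual action of $\T/C_p\simeq\T$. The spectrum of cyclotomic maps from $\bS$ to $X$ is
\[
\TC(X)=\operatorname{fib}\big(\varphi-\can:X^{h\T}\to (X^{tC_p})^{h\T}\big).
\]
We denote by $\partial$ the boundary map of this fiber sequence.

Topological Hochschild homology $\THH$ is a symmetric monoidal functor from small idempotent complete stable $\infty$-categories to cyclotomic spectra. The cyclotomic trace $K\to\TC\circ\THH$ is a lax symmetric monoidal transformation (see~\cite{BGT,HN,NS}). In particular, an element of $K_t(\bS)$ defines a cyclotomic map $\Sigma^t\bS\to\bS$.

If $\Pi$ is a monoid, then $\THH(\bS[\Pi])$ is the suspension spectrum of the cyclic nerve of $\Pi$. In this case $\varphi=\can\circ\,\psi$, where $\psi:X\to X^{hC_p}$ is induced by repeating a cyclic word $p$ times~\cite[Lemma~IV.3.1]{NS}.

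\subsection{Trivial coefficients}
Let $\Z_p^{\triv}$ be $\Z_p$ with the trivial cyclotomic structure. Let $u$ be the generator of $H^2(B\T;\Z)$, placed in homotopical degree $-2$. Multiplication by $u$ is the periodicity operator of cyclic homology. We have
\[
\pi_*\Z_p^{h\T}=\Z_p[u],\qquad \pi_*(\Z_p^{tC_p})^{h\T}=\Z_p[u^{\pm1}],\qquad \can(u)=u,\qquad\varphi(u)=pu .
\]
Hence, for $i\geq1$, the map $\partial$ identifies $\Z_pu^{-i}$ with $\pi_{2i-1}\TC(\Z_p^\triv)$.

For a $\Z_p$-module spectrum $X$ with $\T$-action, set $X^{[k]}=X^{h\T}/u^k$. This is an iterated extension of $X,\Sigma^{-2}X,\ldots,\Sigma^{2-2k}X$. Thus the functor $X\mapsto X^{[k]}$ lowers connectivity by at most $2k-2$. The class $u$ of the group $\T/C_p$ pulls back to $pu$, and so
\begin{equation}\label{eq:trunc}
\begin{gathered}
\pi_*(\Z_p^{hC_p})^{[k]}=\Z_p[u]/(pu)^k,\qquad \pi_*(\Q_p^{hC_p})^{[k]}=\Q_p[u]/u^k,\\
\pi_*(\Z_p^{tC_p})^{[k]}=(\Z/p^k)[u^{\pm1}].
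\end{gathered}
\end{equation}

\subsection{The $K$-theory of the sphere}

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item \textup{(Waldhausen~\cite{Wa})} For every group $\Gamma$, the map $K(\bS[\Gamma])\to K(\Z\Gamma)$ is a rational equivalence.
\item \textup{(Borel~\cite{Bo})} $K_t(\bS)\otimes\Q$ has dimension $1$ for $t=0,5,9,13,\ldots$, and vanishes otherwise.
\item \textup{(B\"okstedt--Hsiang--Madsen~\cite{BHM}; see also~\cite{Ro})} As $p$ is odd and regular, the cyclotomic trace $K_t(\bS)\to\pi_t\TC(\bS)^\wedge_p$ is rationally injective.
\end{enumerate}
\end{theorem}

For a bounded below spectrum $X$ we have $\TC(X^\triv)^\wedge_p\simeq(X\otimes\TC(\bS))^\wedge_p$ (see~\cite{CMM,AMMN}). Moreover, $\TC(\bS)^\wedge_p$ is bounded below and of finite type over $\Z_p$. Therefore $\TC(\bS)^\wedge_p\to\TC(\Z_p^\triv)$ is a Hurewicz map and is a rational equivalence. This gives the form of (3) that we need.

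\begin{corollary}\label{cor:zeta}
If $\beta\in K_{2i-1}(\bS)$ has infinite order, then its image in $\pi_{2i-1}\TC(\Z_p^\triv)$ is $\partial(\zeta u^{-i})$ for some nonzero $\zeta\in\Z_p$.
\end{corollary}

\section{The Homogeneous Component and Step Loops}\label{sec:loops}
In this section we describe the identity component of the cyclic nerve together with its length filtration. In Sections~\ref{sec:loops}--\ref{sec:growth}, the group $\Gamma$ has a symmetric generating set with fewer than $\Delta$ elements, where $\Delta\geq2$ is an integer. We write $|\cdot|$ for word length and $d$ for the left invariant word metric. A ball of integer radius $r$ has at most $\Delta^r$ elements.

Let $B$ be the realization of the cyclic nerve of $\Gamma$. Its $q$-simplices are the tuples $(\phi_0,\ldots,\phi_q)$ in $\Gamma^{q+1}$. Those with $\sum|\phi_i|\leq L$ form a $\T$-invariant subcomplex $B_L$. The conjugacy class of $\phi_0\cdots\phi_q$ splits $B$ into components $B_{[\phi]}$.

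Let $E$ be the realization of the standard cyclic set $\Gamma^{\bullet+1}$, whose faces delete an entry. It is contractible and $\Gamma$ acts freely on it. As in~\cite[\S4]{Po}, the formula
\[
(v_0,\ldots,v_q)\longmapsto(v_q^{-1}v_0,\ v_0^{-1}v_1,\ \ldots,\ v_{q-1}^{-1}v_q)
\]
gives a $\T$-equivariant identification $E/\Gamma=B_{[1]}$. In particular, $B_{[1]}$ is a model for $B\Gamma$. We shall use the standard fact~\cite{BHM} that the composite
\begin{equation}\label{eq:dennis}
\Sigma^\infty_+B\Gamma\longrightarrow K(\bS[\Gamma])\longrightarrow\THH(\bS[\Gamma])=\Sigma^\infty_+B
\end{equation}
is the inclusion of this component.

Consider the point of the simplex $(v_0,\ldots,v_q)$ with barycentric coordinates $(t_0,\ldots,t_q)$. It defines a step function on the circle, with values $v_0,\ldots,v_q$ on consecutive arcs of relative lengths $t_0,\ldots,t_q$. In this way $E$ is the set of step functions from the circle to $\Gamma$, taken modulo finite sets, and $\T$ acts by rotation (see~\cite{Dr}). The \emph{variation} of a step function is the sum of the sizes of its jumps for the metric $d$. The preimage $E_L$ of $B_L$ in $E$ consists of the loops of variation at most $L$. Thus
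\[
(B_L\cap B_{[1]})_{h\T}\simeq(E_L)_{h(\Gamma\times\T)} .
\]
Given $c\in H^j(\Gamma;\Q)$, we pull it back to $E_{h(\Gamma\times\T)}$ and extend it by zero to the other components of $B$. The resulting class in $H^j_\T(B;\Q)$ is again denoted by $c$.

\section{Random Weights and Ties}\label{sec:ties}
In this section we let the elements of $\Gamma$ compete to be the center of a short piece of a loop. We show that, with suitable handicaps, few of them can tie for first place.

For a step function $\gamma$ with values in $\Gamma$, and for $v\in\Gamma$, set
\begin{equation}\label{eq:Phi}
\Phi_\gamma(v,t)=\int_t^{t+1}d(v,\gamma(s))\,ds .
\end{equation}
In this section $\gamma$ is defined on the interval $(0,2)$, and $0\leq t\leq\frac12$.

\begin{lemma}\label{lem:sampling}
For every sufficiently large integer $\ell$ there is a set $\cS(\ell)$ of at most $2^{7\ell}\Delta^{5\ell}$ step functions with the following property. Let $\gamma$ have variation at most $\ell$ and values within distance $4\ell$ of $1$. Let $A\subset\Gamma$ have at most $\ell$ elements. Then there is $\gamma'\in\cS(\ell)$ such that, for all $t$,
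\[
|\Phi_{\gamma'}(v,t)-\Phi_\gamma(v,t)|\leq
\begin{cases}3&\text{for all }v\in\Gamma,\\ 3\ell^{-1/3}&\text{for }v\in A.\end{cases}
\]
The lower bound on $\ell$ is an absolute constant.
\end{lemma}
\begin{proof}
Cut $(0,2)$ into $2\ell$ open intervals of length $1/\ell$. Let $\ell_a$ be the variation of $\gamma$ on the $a$-th one, and cut that interval into $\max(1,\ell_a)$ equal \emph{cells}. There are at most $3\ell$ cells. On each of them, the length of the cell times the diameter of the set of values of $\gamma$ is at most $1/\ell$.

Choose a uniform random point in each cell, independently. Let $\gamma'$ be constant on each cell, equal to the value of $\gamma$ at the chosen point. The integral of $d(\gamma,\gamma')$ over a cell is at most $1/\ell$. This gives the first bound.

For fixed $v$, the integrals of $d(v,\gamma')-d(v,\gamma)$ over the cells are independent, have mean zero, and are bounded by $1/\ell$. By Hoeffding's inequality, a given initial partial sum exceeds $\ell^{-1/3}$ in absolute value with probability at most $2\exp(-\ell^{1/3}/6)$. As $v$ ranges over $A$, there are at most $3\ell^2$ such sums. So for large $\ell$ we can choose $\gamma'$ so that none of them exceeds $\ell^{-1/3}$. For $v\in A$ the error in $\Phi$ is then at most $2(\ell^{-1/3}+\ell^{-1})\leq3\ell^{-1/3}$.

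It remains to count the functions $\gamma'$ that can occur. There are at most $2^{3\ell}$ choices for the integers $\ell_a$, and at most $\Delta^{4\ell}$ for the first value. The jumps of $\gamma'$ have total size at most $\ell$. So there are at most $2^{4\ell}$ choices for their sizes, and then at most $\Delta^\ell$ choices for the jumps themselves.
\end{proof}

The next lemma is a variant of the estimate in~\cite{MPX}.

\begin{lemma}\label{lem:exp}
Consider finitely many independent random variables $a_v+\xi_v$, where the $a_v$ are constants and the $\xi_v$ are exponential with rate $\lambda$. The probability that $\nu$ of them lie in an interval of length $\delta$, and are all within $4$ of the maximum, is at most $e^{4\lambda\nu}(\lambda\delta)^{\nu-1}$.
\end{lemma}
\begin{proof}
Suppose that the smallest of these $\nu$ values is $z$ and has rank $m+1$ from the top. Then the $m$ largest values exceed $z$ by at most $4$, and at least $\nu-1$ of them exceed it by at most $\delta$.

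Fix $m$. Condition on the set of indices of the $m$ largest values, and on all the other values. The $m$ largest values are then independent, each distributed as $\max(a_v,z)$ plus an exponential variable. Each exceeds $z$ by at most $x$ with probability at most $1-e^{-\lambda x}$. Therefore the probability in question is at most
\[
\sum_{m\geq\nu-1}\binom{m}{\nu-1}(\lambda\delta)^{\nu-1}(1-e^{-4\lambda})^{m-\nu+1}=e^{4\lambda\nu}(\lambda\delta)^{\nu-1}.\qedhere
\]
\end{proof}

Given a bounded function $\xi:\Gamma\to\R$, we define the \emph{score} of $v$ by
\[
\sigma_\gamma(v)=\xi(v)-\min_{0\leq t\leq1/2}\Phi_\gamma(v,t).
\]

\begin{proposition}\label{prop:ties}
Let $0<\epsilon\leq1$. There are an integer $\kappa\geq4$ and a number $0<\eta\leq1$, depending only on $\epsilon$ and $\Delta$, with the following property. Let $\Gamma'$ be a normal subgroup of finite index in $\Gamma$ with no nontrivial element of length at most $18\kappa$. Then there is a $\Gamma'$-invariant function $\xi:\Gamma\to[0,\kappa]$ such that, for every integer $\ell\geq\kappa$ and every $\gamma$ of variation at most $\ell$, fewer than $\epsilon\ell$ elements $v$ satisfy
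\begin{equation}\label{eq:winner}
\sigma_\gamma(v)\geq\max(\sup\sigma_\gamma,-\kappa)-\eta .
\end{equation}
\end{proposition}
\begin{proof}
Let $\xi$ be given by independent exponential variables of rate $\lambda=20\log\Delta$, indexed by the finite set $\Gamma/\Gamma'$. Balls of radius $9\kappa$ inject into this set. For $v_0\in\Gamma$, let $\mathcal E(v_0)$ be the event that one of the following happens.
\begin{itemize}
\item We have $\xi(v_0)>\kappa$.
\item There are $\ell\geq\kappa$, a function $\gamma'\in v_0\cS(\ell)$, and $\nu=\lceil\epsilon\ell\rceil$ points of the ball of radius $9\kappa$ around $v_0$, such that the scores $\sigma_{\gamma'}$ of these points lie in an interval of length $7\ell^{-1/3}$ and are within $4$ of the maximal score on that ball.
\end{itemize}
This event depends only on the coset of $v_0$. By Lemmas~\ref{lem:sampling} and~\ref{lem:exp}, its probability is at most
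\[
\Delta^{-20\kappa}+\sum_{\ell\geq\kappa}2^{7\ell}\Delta^{5\ell}e^{4\lambda\nu}(7\lambda\ell^{-1/3})^{\nu-1}.
\]
The summand is $\exp(-\frac\epsilon3\ell\log\ell+O(\ell))$. So for large $\kappa$ the probability is at most $2\Delta^{-20\kappa}$. Each event shares variables with fewer than $\Delta^{18\kappa}$ others, and $2e\Delta^{-2\kappa}\leq1$. By the Lov\'asz local lemma~\cite[Ch.~5]{AS}, there is a choice of $\xi$ for which none of the events occurs. In particular $0\leq\xi\leq\kappa$. We also take $\kappa\geq64$, and we set $\eta=(\Delta^{9\kappa}/\epsilon)^{-1/3}$.

If $v$ satisfies~\eqref{eq:winner}, then $\Phi_\gamma(v,t)\leq2\kappa+1$ for some $t\in[0,\frac12]$. Two intervals $[t,t+1]$ of this kind overlap in length at least $\frac12$. Hence any two such elements are at distance at most $4(2\kappa+1)\leq9\kappa$. There is thus nothing to prove when $\epsilon\ell>\Delta^{9\kappa}$, and we may assume that $\eta\leq\ell^{-1/3}$.

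Suppose that a set $A$ of $\lceil\epsilon\ell\rceil$ elements satisfies~\eqref{eq:winner}, and pick $v_0\in A$. Some value of $\gamma$ is within $2\kappa+1$ of $v_0$, so all its values are within $4\ell$ of $v_0$. Lemma~\ref{lem:sampling}, translated by $v_0$, gives $\gamma'\in v_0\cS(\ell)$. On $A$ the scores $\sigma_{\gamma'}$ lie in an interval of length $\eta+6\ell^{-1/3}\leq7\ell^{-1/3}$. They are within $3+4\ell^{-1/3}\leq4$ of $\sup\sigma_{\gamma'}$. Therefore $\mathcal E(v_0)$ occurs, which is a contradiction.
\end{proof}

\section{The Periodicity Class on Loops of Bounded Length}\label{sec:integrality}
In this section we use Proposition~\ref{prop:ties} to construct a section of a vector bundle over the space of step loops. We then derive the integrality theorem. We keep the data $\epsilon,\kappa,\eta,\Gamma',\xi$ of that proposition and set $\rho=2\kappa+1$.

\subsection{Markers}
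Let $L=\kappa M$, where $M$ is a positive integer. We parametrize the circle by $\R/M\Z$. For $\gamma\in E_L$, formula~\eqref{eq:Phi} defines $\Phi(v,t)=\Phi_\gamma(v,t)$ for all $t\in\R/M\Z$. Set
\[
\sigma^*=\max_{v,t}\big(\xi(v)-\Phi(v,t)\big),\qquad
\omega_v(t)=\big(\xi(v)-\Phi(v,t)-\sigma^*+\eta\big)_+ .
\]
On one of the $M$ open unit intervals the variation of $\gamma$ is at most $\kappa$. Hence $\sigma^*\geq-\kappa$, and so
\begin{equation}\label{eq:omega}
\omega_v(t)>0\ \Longrightarrow\ \Phi(v,t)<\rho .
\end{equation}

Let $2\rho<\theta<2\rho+1$. If the set $\{t:\Phi(v,t)<\theta\}$ is not the whole circle, then its components are open arcs. Let $\mathcal J(v,\theta)$ be the set of those arcs on which $\omega_v$ is not identically zero. If the set is the whole circle, let $\mathcal J(v,\theta)$ be empty. For $J\in\mathcal J(v,\theta)$, let $z(v,J)\in J$ be the barycenter of the measure $\omega_v(t)\,dt$ on $J$. We define a positive measure on the circle by
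\[
\mu_\gamma=\sum_v\int_{2\rho}^{2\rho+1}\sum_{J\in\mathcal J(v,\theta)}\Big(\int_J\omega_v\Big)\,\delta_{z(v,J)}\;d\theta .
\]
The map $\gamma\mapsto\mu_\gamma$ is $\Gamma'$-invariant and commutes with rotations.

\begin{lemma}\label{lem:markers}
\begin{enumerate}
\item The measure $\mu_\gamma$ is supported on at most $12\epsilon L$ points.
\item If $\mu_\gamma=0$, then $\frac1M\int_0^Md(v,\gamma(s))\,ds\leq2\rho$ for some $v\in\Gamma$.
\item The Fourier coefficients of $\mu_\gamma$ are continuous functions of $\gamma\in E_L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Cover the circle by the $2M$ intervals $H=[a,a+\frac12]$, where $a\in\frac12\Z/M\Z$. Let $\ell_H$ be the variation of $\gamma$ on $(a,a+2)$, so that $\sum\ell_H\leq4L$. If $\omega_v$ is not identically zero on $H$, then $v$ satisfies~\eqref{eq:winner} for the restriction of $\gamma$ to $(a,a+2)$. Let $n_v$ be the number of intervals $H$ on which $\omega_v$ is not identically zero. Proposition~\ref{prop:ties} gives
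\[
\sum_vn_v\leq\sum_H\epsilon(\kappa+\ell_H)\leq6\epsilon L .
\]

Fix $v$. Suppose that $t\leq s\leq t'$ lie in $H$ and that $\omega_v(t),\omega_v(t')>0$. Then $[s,s+1]$ is contained in $[t,t+1]\cup[t',t'+1]$, so~\eqref{eq:omega} gives $\Phi(v,s)<2\rho$. Thus each of the $n_v$ nonempty pieces $H\cap\{\omega_v>0\}$ is either contained in a given arc $J$ or disjoint from it.

As $\theta$ varies, any two arcs $J$ are nested or disjoint. The sets of pieces that they contain are therefore nested or disjoint nonempty subsets of a set with $n_v$ elements. There are at most $2n_v$ such subsets. Two arcs that contain the same pieces are nested and have the same barycenter. Hence $v$ contributes at most $2n_v$ points to the support.

(2) Let $(v,t)$ realize the maximum $\sigma^*$, so that $\omega_v(t)>0$. If $\max\Phi(v,\cdot)>2\rho$, then $\mathcal J(v,\theta)$ is nonempty for all $\theta$ close to $2\rho$, and so $\mu_\gamma\neq0$. Otherwise, we average the inequality $\Phi(v,\cdot)\leq2\rho$ over the circle.

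(3) It is enough to work on a closed simplex of $E_L$. There only finitely many $v$ contribute, and the functions $\Phi(v,\cdot)$ and $\omega_v$ depend continuously on $\gamma$ in the uniform norm. The $a$-th Fourier coefficient is
\[
\sum_v\iint\omega_v(t)\exp\big(-2\pi i\,a\,z(v,J_{\theta,t})/M\big)\,dt\,d\theta .
\]
Here $J_{\theta,t}$ is the arc of $\mathcal J(v,\theta)$ that contains $t$, and the integrand is zero if there is no such arc.

Let $\gamma_n\to\gamma$. The local maximum values of $\Phi_\gamma(v,\cdot)$ form a countable set, and we fix $\theta$ outside it. If $\max\Phi_\gamma(v,\cdot)<\theta$, then the same holds for $\gamma_n$ when $n$ is large. Otherwise the maximum is greater than $\theta$. In that case $\Phi_\gamma(v,\cdot)$ takes values greater than $\theta$ arbitrarily close to each endpoint of each arc. So for every $t$ with $\omega_v(t)>0$, the endpoints of $J_{\theta,t}$ converge, and hence so does its barycenter. Where $\omega_v(t)=0$ the integrand tends to zero. The claim follows by dominated convergence.
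\end{proof}

\subsection{Integrality}
Let $m=\lceil12\epsilon L\rceil$, and set
\[
f(\gamma)=\big(\hat\mu_\gamma(1),\ldots,\hat\mu_\gamma(m)\big)\in\C^m .
\]
This is a continuous, $\Gamma'$-invariant, $\T$-equivariant map to the representation with weights $1,\ldots,m$, up to a common sign. It is thus a section of a vector bundle over $X=(E_L)_{h(\Gamma'\times\T)}$ whose Euler class is $\pm m!\,u^m$. By Lemma~\ref{lem:markers}(1) and the Vandermonde determinant, $f(\gamma)=0$ only if $\mu_\gamma=0$.

Next, set
\[
w_v(\gamma)=\Big(2\rho+1-\frac1M\int_0^Md(v,\gamma(s))\,ds\Big)_+ .
\]
Let $U\subset E_L$ be the open set where some $w_v$ is positive. By Lemma~\ref{lem:markers}(2), it contains the zeros of $f$. Any two elements $v$ with $w_v(\gamma)>0$ are at distance at most $4\rho+2$. So the normalized weights $w_v$ define a $\Gamma$-equivariant, $\T$-invariant map from $U$ to the Rips complex $\mathcal R$ of $\Gamma$ at scale $4\rho+2$.

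The complex $\mathcal R$ does not depend on $L$. It has finite stabilizers and finitely many orbits of simplices, so $\mathcal R_{h\Gamma}$ has finitely generated homology in each degree. Given $c\in H^j(\Gamma;\Q)$, there is therefore an integer $D_0\geq1$ such that $D_0c$ lifts to $H^j(\mathcal R_{h\Gamma};\Z)$. Consequently $D_0c$ lifts to an integral class on $X_1=U_{h(\Gamma'\times\T)}$.

Let $X_0\subset X$ be the open set where $f\neq0$. Then $X=X_0\cup X_1$. Pulling back the Thom class by $f$ lifts the Euler class to
\[
H^{2m}(X,X_0;\Z)\simeq H^{2m}(X_1,X_1\cap X_0;\Z).
\]
We multiply this relative class by the integral lift of $D_0c$ on $X_1$, and map the product to $H^{j+2m}(X;\Z)$. Its rational image is $\pm D_0\,m!\,u^mc$. Finally, we apply the transfer along the finite covering $X\to(E_L)_{h(\Gamma\times\T)}$, which multiplies this rational class by $[\Gamma:\Gamma']$. We have proved the following statement.

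\begin{theorem}\label{thm:integrality}
Let $0<\epsilon\leq1$. There is an integer $\kappa$, depending only on $\epsilon$ and $\Delta$, with the following property. Suppose that $\Gamma$ has a normal subgroup of finite index with no nontrivial element of length at most $18\kappa$. Let $c\in H^j(\Gamma;\Q)$. Then there is an integer $D\geq1$ such that, for every positive multiple $L$ of $\kappa$ and for $m=\lceil12\epsilon L\rceil$, the class
\[
D\,m!\,u^mc\in H^{j+2m}_\T(B_L;\Q)
\]
is the image of an integral class.
\end{theorem}

\begin{remark}
When $H_j(\Gamma;\Z)$ is finitely generated, a multiple of $c$ is already integral on $B$, and one can take $m=0$. This is the situation of~\cite{BHM}.
\end{remark}

\section{The Cyclotomic Trace and Word Length}\label{sec:growth}
In this section we show that a relation in $K(\bS[\Gamma])$ is witnessed, up to homotopical degree $q$, by cyclic words of length $O(q)$. No hypothesis on $\Gamma$ is needed beyond finite generation.

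\subsection{The Rees algebra}
Let $P=\bS[\tau]$ be the monoid algebra of $\N$. With the trivial $\T$-action and the Frobenius $\tau\mapsto\tau^p$, it is a commutative cyclotomic algebra over $\THH(P)$ (see~\cite[\S11.1]{BMS}). For a $P$-algebra $R$ we thus have a cyclotomic $P$-module
\[
\THH(R/P)=\THH(R)\otimes_{\THH(P)}P .
\]
Suppose that $R$ is graded, with $\tau$ in weight $1$. Then so is $\THH(R/P)$, and its Frobenius is the sum of maps from the weight $w$ part to the Tate construction of the weight $pw$ part (see~\cite[Appendix~A]{AMMN}).

We apply this to $R=\bS[\Pi]$, where
\[
\Pi=\{(g,w)\in\Gamma\times\N:|g|\leq w\},\qquad\tau=(1,1).
\]
We have $R[\tau^{-1}]=\bS[\Gamma\times\Z]$. The monoid $\Pi$ is a free $\N$-set, with basis the elements $(g,|g|)$. Hence the $q$-simplices of its cyclic nerve relative to $\N$ are the tuples $(\phi_0,\ldots,\phi_q;w)$ with $\sum|\phi_i|\leq w$. It follows that
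\[
T:=\THH(R/P)=\bigoplus_{w\geq0}\Sigma^\infty_+B_w,\qquad
T':=\THH(R[\tau^{-1}]/P)=\bigoplus_{w\in\Z}\Sigma^\infty_+B .
\]
The element $\tau$ acts on $T$ by the inclusions $B_w\subset B_{w+1}$. In weight $w$ the Frobenius of $T$ is $\can\circ\,\psi$, where
\[
\psi:\Sigma^\infty_+B_w\longrightarrow(\Sigma^\infty_+B_{pw})^{hC_p}
\]
is given by $p$-fold repetition.

\subsection{Torsion modules}
For $N\geq1$, let $Q_N$ be the associative $P$-algebra obtained by freely adjoining a null-homotopy of $\tau^N$. In other words, $Q_N$ is the pushout of the two maps from the free algebra $P\langle x\rangle$ to $P$ given by $x\mapsto\tau^N$ and $x\mapsto0$. It is graded, with $x$ in weight $N$. Set $Y=\THH(Q_N/P)$.

\begin{lemma}\label{lem:Y}
We have $Y[\tau^{-1}]=0$, and the weight $w$ part $Y_w$ is $(w/N-1)$-connective.
\end{lemma}
\begin{proof}
The first claim holds because $Q_N[\tau^{-1}]=0$. Modulo $\tau$, the algebra $Q_N$ is free on a class of degree $1$ and weight $N$. The cyclic bar construction shows that the weight $w$ part of the $\THH$ of this free algebra is $w/N$-connective. That weight $w$ part is the cofiber of $\tau:Y_{w-1}\to Y_w$. As the colimit of the $Y_w$ is zero, $\Sigma Y_w$ is built from these cofibers in weights greater than $w$.
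\end{proof}

Let $\cD_N$ be the stable $\infty$-category of $Q_N$--$R$-bimodules over $P$ that are perfect over $R$. Its objects are the perfect $R$-modules equipped with a null-homotopy of $\tau^N$. The substitution $x\mapsto\tau x$ gives maps $Q_{N+1}\to Q_N$, and hence functors $\cD_N\to\cD_{N+1}$. Let $\cK_N$ be the cofiber of the forgetful map $K(\cD_N)\to K(R)$.

\begin{lemma}\label{lem:colim}
The colimit of the spectra $\cK_N$ is $K(R[\tau^{-1}])$.
\end{lemma}
\begin{proof}
By the localization theorem and the continuity of $K$, it is enough to identify the colimit of the $\cD_N$ with the full subcategory of $\Perf(R)$ on which $\tau$ is nilpotent. Every such module lifts to some $\cD_N$. As $Q_N$ is obtained from $P$ by attaching one cell of dimension $1$, there are fiber sequences
\[
\map_{\cD_N}(X,X')\longrightarrow\map_R(X,X')\longrightarrow\map_R(\Sigma X,X').
\]
Passing from $N$ to $N+1$ acts by the identity on the middle term and by $\tau$ on the last term. Since $\tau$ is nilpotent on $X'$, the last term vanishes in the colimit.
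\end{proof}

Let $I$ be the fiber of the unit $P\to Y$. This is a graded cyclotomic $P$-module. We write $\map_P$ for mapping spectra of cyclotomic $P$-modules, with the gradings ignored. The tensor product of modules gives functors
\[
\Perf(Q_N)\otimes\cD_N\to\Perf(R),\qquad\Perf(P)\otimes\Perf(R)\to\Perf(R).
\]
They are $P$-linear in the first variable and agree on $\Perf(P)\otimes\cD_N$. We apply $\THH$, change base to $P$, and compose with the cyclotomic trace. This gives a commutative square of $K(\bS)$-modules,
\[
\begin{array}{ccc}
K(\cD_N)&\longrightarrow&\map_P(Y,T)\\
\downarrow&&\downarrow\\
K(R)&\longrightarrow&\map_P(P,T).
\end{array}
\]
On vertical cofibers we obtain a $K(\bS)$-linear map
\begin{equation}\label{eq:dagger}
\cK_N\longrightarrow\map_P(I,T).
\end{equation}
The construction is natural in the $P$-algebra $R$. For $R[\tau^{-1}]$ we have $\cD_N=0$ and $\map_P(Y,T')=0$. So in that case~\eqref{eq:dagger} is just the cyclotomic trace $K(R[\tau^{-1}])\to\TC(T')$.

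\subsection{Relations in $K$-theory}
Suppose that we are given finitely many elements $\beta_t\in K_t(\bS)$ and $x_t\in K_{n-t}(\bS[\Gamma])$, with $0\leq t\leq n$, such that $\sum\beta_tx_t=0$. Let $Z$ be the cofiber of the cyclotomic map
\begin{equation}\label{eq:Z}
(\beta_t):\Sigma^n\bS\longrightarrow\bigoplus_t\Sigma^{n-t}\bS .
\end{equation}
It is connective. Let $\iota_t:\Sigma^{n-t}\bS\to Z$ be the canonical maps.

\begin{proposition}\label{prop:growth}
There are an integer $N\geq1$, spectra $Z_w$ with $\T$-action for $w\geq0$, and equivariant maps
\[
F:Z\to\Sigma^\infty_+B,\qquad F_w:Z_w\to\Sigma^\infty_+B_w,\qquad
\jmath_w:Z_w\to Z,\qquad\varphi_w:Z_w\to Z_{pw}^{tC_p},
\]
with the following properties. All homotopies are equivariant.
\begin{enumerate}
\item The map $F\iota_t$ is the trace of $x_t$.
\item The cofiber of $\jmath_w$ is $(w/N-1)$-connective.
\item The map $F\jmath_w$ is homotopic to $F_w$ followed by the inclusion of $B_w$ in $B$.
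\item We have $\varphi\,\jmath_w\simeq\jmath_{pw}^{tC_p}\varphi_w$ and $F_{pw}^{tC_p}\varphi_w\simeq\can\,\psi\,F_w$.
\end{enumerate}
\end{proposition}
\begin{proof}
Send the $x_t$ to $K_*(R[\tau^{-1}])$ by the inclusion $\Gamma\subset\Gamma\times\Z$. By Lemma~\ref{lem:colim}, for $N$ large they lift to classes $\tilde x_t\in\pi_{n-t}\cK_N$ with $\sum\beta_t\tilde x_t=0$. Under~\eqref{eq:dagger} these classes become maps $\Sigma^{n-t}I\to T$ that satisfy the same relation. Hence they extend to a map of cyclotomic $P$-modules
\[
G:Z\otimes I\longrightarrow T .
\]

Set $Z_w=Z\otimes I_w$, and let $\varphi_w$ be the weight $w$ part of the Frobenius of $Z\otimes I$. Let $\jmath_w$ be induced by $I_w\to P_w=\bS$. Its cofiber is $Z\otimes Y_w$, so (2) follows from Lemma~\ref{lem:Y}. The first relation in (4) holds because $I\to P$ is a map of graded cyclotomic spectra.

Let $F_w$ be the restriction of $G$ to $Z_w$, followed by the projection of $T$ onto its weight $w$ part. The Frobenius of $T$ multiplies weights by $p$. So its component with values in weight $pw$ factors through the projection onto weight $w$. As $G$ is cyclotomic, this gives the second relation in (4).

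Finally, since $\map_P(Z\otimes Y,T')=0$, the composite of $G$ with $T\to T'$ factors uniquely through $Z\otimes P$. It is thus the $P$-linear extension of a map $Z\to T'$. Let $F$ be the weight zero component of this map. Then (3) follows from $P$-linearity, and (1) follows from the naturality of~\eqref{eq:dagger}.
\end{proof}

\begin{remark}\label{rmk:quotient}
Let $\Gamma\to\overline\Gamma$ be a quotient, and equip $\overline\Gamma$ with the image generating set. The induced map of cyclic nerves preserves the length filtration and commutes with $\psi$. Hence the conclusion of Proposition~\ref{prop:growth} holds for $\overline\Gamma$ and the images of the $x_t$, with the \emph{same} $N$.
\end{remark}

\section{Injectivity of the Assembly Map}\label{sec:proof}
In this section we prove the Main Theorem by comparing Theorem~\ref{thm:integrality} with Proposition~\ref{prop:growth}. Suppose that $\Gamma$ is LEF and that~\eqref{eq:assembly} is not injective.

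\subsection{Reductions}
By Theorem~\ref{thm:known} we may replace $\Z$ by $\bS$. The assembly map is $K(\bS)$-linear. After clearing denominators, we obtain a relation
\begin{equation}\label{eq:relation}
\sum_t\beta_tx_t=0\quad\text{in }K_n(\bS[\Gamma]).
\end{equation}
Here $t$ runs over a nonempty finite subset of $\{0,5,9,\ldots\}$. Each $\beta_t\in K_t(\bS)$ has infinite order. Each $x_t$ is the image of an element of $\pi_{n-t}(\Sigma^\infty_+B\Gamma)$ whose class $\bar x_t\in H_{n-t}(\Gamma;\Q)$ is nonzero.

The index $t=0$ does not occur. Indeed, for $t>0$ the trace of $\beta_t$ in $\pi_t\THH(\bS)=\pi_t\bS$ is torsion. So~\eqref{eq:dennis} and~\eqref{eq:relation} would give $\bar x_0=0$. We may therefore write $t=2i_t-1$. Corollary~\ref{cor:zeta} attaches to each $\beta_t$ a nonzero element $\zeta_t\in\Z_p$.

Both $K$-theory and stable homotopy commute with directed colimits of groups. So we may assume that $\Gamma$ is finitely generated, and we fix a generating set and a bound $\Delta$ as in Section~\ref{sec:loops}. Let $\Gamma_h$ be the group with these generators and with all the relations of $\Gamma$ of length at most $h$. Then $\Gamma$ is the colimit of the $\Gamma_h$. Hence the classes $x_t$ and the relation~\eqref{eq:relation} are defined over some $\Gamma_{h_0}$. Let $N$ be the integer that Proposition~\ref{prop:growth} gives for $\Gamma_{h_0}$. Set
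\[
\epsilon=\frac1{96\,pN},
\]
and let $\kappa$ be given by Theorem~\ref{thm:integrality}.

Take $h\geq\max(h_0,18\kappa)$. A local embedding of the ball of radius $h$ of $\Gamma$ into a finite group defines a homomorphism from $\Gamma_h$ to that group. Its kernel has no nontrivial element of length at most $18\kappa$. The classes $\bar x_t$ are nonzero in the homology of $\Gamma_h$, since their images in the homology of $\Gamma$ are nonzero. From now on we replace $\Gamma$ by $\Gamma_h$. By Remark~\ref{rmk:quotient}, both Proposition~\ref{prop:growth} and Theorem~\ref{thm:integrality} now apply, with the above values of $N$, $\epsilon$ and $\kappa$.

Let $t_0$ be the largest index in~\eqref{eq:relation}. Write $j=n-t_0$, $i=i_{t_0}$ and $\zeta=\zeta_{t_0}$, so that $n+1-j=2i>0$. Choose $c\in H^j(\Gamma;\Q)$ with $\langle c,\bar x_{t_0}\rangle\neq0$, and let $D$ be given by Theorem~\ref{thm:integrality}.

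\subsection{The congruence}
We tensor all the spectra in Proposition~\ref{prop:growth} with $\Z_p^\triv$, without changing the notation. All the maps below are $\Z_p$-linear. By~\eqref{eq:Z}, the element $\sum\iota_t\beta_t$ vanishes in $\pi_n\TC(Z)$. By Corollary~\ref{cor:zeta}, this element is $\partial\sum\iota_t(\zeta_tu^{-i_t})$. Therefore there is $z\in\pi_{n+1}Z^{h\T}$ such that
\begin{equation}\label{eq:z}
\varphi z-\can z=\sum_t\iota_t(\zeta_tu^{-i_t})\qquad\text{in }\pi_{n+1}(Z^{tC_p})^{h\T}.
\end{equation}

Let $w$ be a large multiple of $\kappa$, and set
\[
L=pw,\qquad m=\lceil12\epsilon L\rceil=\Big\lceil\frac w{8N}\Big\rceil,\qquad k=\Big\lfloor\frac w{4N}\Big\rfloor .
\]
Theorem~\ref{thm:integrality} provides an equivariant map
\[
\Theta:\Z_p\otimes\Sigma^\infty_+B_L\longrightarrow\Sigma^{j+2m}\Z_p
\]
whose composite with $\Z_p\to\Q_p$ is $D\,m!\,u^mc$.

For large $w$, the cofiber of $\jmath_L$ is $(j+2m+2)$-connective. Hence $\Theta F_L$ extends uniquely along $\jmath_L$ to an equivariant map $\vartheta:Z\to\Sigma^{j+2m}\Z_p$. The same uniqueness holds with coefficients in $\Q_p$. Together with Proposition~\ref{prop:growth}(3), it shows that
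\begin{equation}\label{eq:theta}
\vartheta=D\,m!\,u^m\cdot cF\qquad\text{as maps }Z\to\Sigma^{j+2m}\Q_p .
\end{equation}
We apply $\vartheta^{tC_p}$ to~\eqref{eq:z}. The result is an equation in $\Z_pu^{m-i}$, whose three terms we compute in turn.

\emph{The right-hand side.} The map $cF\iota_t$ is an element of $\pi_{n-t-j}\Q_p^{h\T}$. This group vanishes for $t<t_0$. For $t=t_0$, the element is $\langle c,\bar x_{t_0}\rangle$, by~\eqref{eq:dennis} and Proposition~\ref{prop:growth}(1). As $\Z_p[u]$ is torsion-free, \eqref{eq:theta} shows that the right-hand side becomes
\[
D\,m!\,\zeta\,\langle c,\bar x_{t_0}\rangle\,u^{m-i}.
\]

\emph{The term $\can z$.} We have $cF(z)\in\pi_{2i}\Q_p^{h\T}=0$. By~\eqref{eq:theta} and torsion-freeness, $\vartheta(z)=0$. Hence $\vartheta^{tC_p}(\can z)=\can\vartheta(z)=0$.

\emph{The term $\varphi z$.} We compute it modulo $p^k$, that is, in the homotopy of $(\Z_p^{tC_p})^{[k]}$ (see~\eqref{eq:trunc}). The cofiber of $Z_w^{[k]}\to Z^{[k]}$ is $(w/N+1-2k)$-connective, and $w/N+1-2k>n+1$ for large $w$. So the image of $z$ in $\pi_{n+1}Z^{[k]}$ lifts to an element $z_w\in\pi_{n+1}Z_w^{[k]}$. By Proposition~\ref{prop:growth}(4),
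\[
\vartheta^{tC_p}\varphi\,\jmath_w\simeq(\vartheta\jmath_L)^{tC_p}\varphi_w\simeq\Theta^{tC_p}F_L^{tC_p}\varphi_w\simeq\can\,\Theta^{hC_p}\psi F_w .
\]
Thus, modulo $p^k$, the element $\vartheta^{tC_p}(\varphi z)$ is the image under $\can$ of
\[
y=\Theta^{hC_p}\psi F_w(z_w)\in\pi_{2i-2m}(\Z_p^{hC_p})^{[k]} .
\]
For large $w$ we have $m-i<k$. So by~\eqref{eq:trunc} this group injects into $\pi_{2i-2m}(\Q_p^{hC_p})^{[k]}$. With coefficients in $\Q_p$, the map $\Theta$ factors through the map $c$, whose target is $\Sigma^j\Q_p$. The image of $y$ therefore comes from $\pi_{2i}(\Q_p^{hC_p})^{[k]}$, which is zero. Hence $y=0$.

Combining the three computations, we find that
\[
v_p\big(D\,\zeta\,\langle c,\bar x_{t_0}\rangle\big)\ \geq\ k-v_p(m!)\ \geq\ k-m\ \geq\ \frac w{8N}-2 .
\]
The left-hand side is the valuation of a nonzero $p$-adic number that does not depend on $w$. Letting $w\to\infty$ gives a contradiction. This proves the Main Theorem.\qed

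\begin{remark}\label{rmk:limit}
For an arbitrary finitely generated group, the local lemma and a compactness argument still produce a weight function $\xi$ as in Proposition~\ref{prop:ties}. However, it need not be invariant under a subgroup of finite index. We use that invariance to return to $\Gamma$ by a transfer, at the cost of a fixed integer. Averaging over all admissible $\xi$ with a real-valued measure would lose the integrality on which the proof rests. We do not know how to avoid this, and the conjecture for general groups remains open.
\end{remark}

\end{document}
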